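\documentclass[a4paper,twoside]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\d{\partial}

\begin{document}

\title{On the non-existence of the low Mach number limit\\ for non-isentropic flows in a periodic box}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the full compressible Navier-Stokes system and the non-isentropic Euler system in the torus $\T^d$, $d\geq2$, with ill-prepared data and temperature variations of order one. Their solutions are known to be bounded on a fixed time interval, uniformly in the Mach number $\eps$.

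We prove that they need not converge. There are smooth data, independent of $\eps$ and arbitrarily close to rest, for which neither the temperature nor the divergence-free part of the velocity has a limit in the sense of distributions, on any initial time interval. No external force is used. In the viscous and heat-conducting case we determine all the limit points. They form a circle, along which the solution turns at constant speed with respect to $\log\eps$.

The cause is an instability of travelling sound waves, with growth rate of order $\eps^{-1/3}$. We reduce it to an ordinary differential system, which we follow up to times of order one by means of a virial identity.
\end{abstract}

\section{Introduction}

Once time and velocity have been rescaled by the Mach number $\eps$, an ideal gas obeys
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\d_t\rho+\div(\rho v)=0,\\[.5ex]
\d_t(\rho v)+\div(\rho v\otimes v)-\mu\div\sigma+\eps^{-2}\nabla p=0,\\[.5ex]
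\d_tp+v\cdot\nabla p+\gamma p\div v=\gamma\Delta\phi(\vartheta)+(\gamma-1)\eps^2\mu\,\sigma:\nabla v,\qquad p=\rho\vartheta .
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $v$, the temperature $\vartheta$ and the pressure $p$. The adiabatic exponent is $\gamma>1$, and
$$\sigma=\zeta(\nabla v+{}^t\nabla v)+\eta\div v\,{\rm Id},\qquad \phi'=\tfrac{\gamma-1}{\gamma}\,\kappa\,k .$$
The viscosities $\zeta,\eta$ and the conductivity $k$ are smooth functions of $\vartheta$, with $k>0$, $\zeta>0$ and $\eta+\zeta>0$. The numbers $\mu,\kappa\in[0,1]$ are fixed. Thus $\mu=\kappa=1$ gives the full Navier-Stokes system, and $\mu=\kappa=0$ the non-isentropic Euler system. The space variable lies in $\T^d=(\mathbb R/2\pi\mathbb Z)^d$, with $d\geq2$.

We take ill-prepared data with temperature variations of order one:
\begin{equation}\label{data}
p|_{t=0}=1+\eps q_0,\qquad v|_{t=0}=v_0,\qquad \vartheta|_{t=0}=\vartheta_0\,(1+\eps q_0)^{1-\varsigma}.
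\end{equation}
The functions $q_0$, $v_0$ and $\vartheta_0>0$ are smooth and independent of $\eps$. The fixed number $\varsigma\in[0,1]$ is a matter of convention: $\varsigma=1$, $1/\gamma$ and $0$ amount to prescribing the temperature, the entropy and the density, respectively.

Letting $\eps$ go to $0$ formally, as in \cite{Lions}, leads to the low Mach number system
\begin{equation}\label{limit}
\left\{\begin{array}{l}
\d_t\rho+\div(\rho v)=0,\qquad \rho\vartheta=1,\qquad \div v=\Delta\phi(\vartheta),\\[.5ex]
\rho(\d_tv+v\cdot\nabla v)-\mu\div\sigma+\nabla Q=F,
\end{array}\right.
\end{equation}
with $F=0$. Danchin and Liao \cite{DL} proved its well-posedness in critical Besov spaces over $\mathbb R^d$, as a first step towards justifying the limit.

\medbreak
For barotropic flows the limit is well understood, even in the torus \cite{Schochet,LM,Danchin}. Sound waves do not disperse there, but the mean force that they exert is a gradient. Temperature variations of order $\eps$ are treated in \cite{FN}. For variations of order one, M\'etivier and Schochet \cite{MS1} (Euler) and Alazard \cite{Alazard} (Navier-Stokes) obtained bounds independent of $\eps$, in $\mathbb R^d$ and in $\T^d$. They deduced convergence in $\mathbb R^d$ from the local decay of sound. Later works concern domains with boundaries \cite{Sun,GJJO} and the cylinder $\mathbb R\times\T^2$ \cite{JLM}.

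The periodic case is harder, because the acoustic frequencies depend on the solution and may cross. Averaged equations, which contain a force $F$ generated by sound, were derived formally by Bresch, Desjardins, Grenier and Lin \cite{BDGL} and by M\'etivier and Schochet \cite{MS2}; see also \cite{BDG}. The paper \cite{MS2} proves a generic averaging theorem for finite-dimensional models, and convergence for the Euler system in dimension one. Justifying the limit for general data in $\T^d$, $d\geq2$, was left as an open problem (it is stated as such in \cite{JJL}, for instance).

We show here that this problem has a negative answer: \emph{in general the limit does not exist}.

\medbreak
Our data consist of a single travelling sound wave on top of a flow with a threefold symmetry. Put
$$(\cT f)(x)=f\bigl(x+\tfrac{2\pi}3e_1\bigr),\qquad \varpi=e^{2i\pi/3},\qquad A_af=-\div(a\nabla f).$$
We call $f$ \emph{symmetric} if $\cT f=f$. The operator $A_a$ acts on functions with mean zero, and $\PP$ is the projector onto divergence-free vector fields.

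\begin{defi}
A smooth positive symmetric function $\vartheta_0$ is \emph{admissible} if there exist $\lambda$ and $\psi_0$ with
$$A_{\vartheta_0}\psi_0=\lambda\psi_0,\qquad \cT\psi_0=\varpi\psi_0,\qquad \|\psi_0\|_{L^2}=1,$$
such that, with $b=\sum_j(\d_j\psi_0)^2$:
\begin{itemize}
\item[(A1)] the eigenspace of $\lambda$ is spanned by $\psi_0$ and $\bar\psi_0$, and $4\lambda$ is not an eigenvalue;
\item[(A2)] $\PP(b\nabla\vartheta_0)\neq0$;
\item[(A3)] $\displaystyle\mathsf k:=\int\Bigl(\varsigma\vartheta_0\psi_0+\frac{\vartheta_0^2}{\gamma\lambda}\Delta\psi_0\Bigr)b\,dx\neq0$.
\end{itemize}
\end{defi}

\begin{prop}\label{p:adm}
Admissible functions form an open dense subset of the smooth positive symmetric functions. They include trigonometric polynomials arbitrarily close to $1$.
\end{prop}

Our main result reads as follows.

\begin{thm}\label{th1}
Let $d\geq2$ and $\mu,\kappa\in[0,1]$. Let $\vartheta_0$ be admissible, let $u_0$ be any smooth symmetric divergence-free field, and let $c_0\in\C\setminus\{0\}$. Set
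$$q_0=\sqrt\gamma\,\Re(c_0\psi_0),\qquad v_0=u_0+\nabla\phi(\vartheta_0)-\lambda^{-1/2}\vartheta_0\nabla\Im(c_0\psi_0).$$
There exist $T>0$, $C>0$ and $z\in\C\setminus\{0\}$ such that the solutions of \eqref{NS}--\eqref{data} satisfy
\begin{equation}\label{main}
\limsup_{\eps\to0}\ \Bigl|\int\vartheta^\eps(t)\,b\,dx-z\,t^2\,\eps^{\,i/\sqrt{27}}\Bigr|\leq Ct^3\qquad\hbox{for all }t\in[0,T].
\end{equation}
For every $T'\in(0,T]$, none of the families $\rho^\eps$, $\vartheta^\eps$, $v^\eps$, $\PP v^\eps$ converges in $\mathcal D'((0,T')\times\T^d)$ as $\eps\to0$. There are uncountably many limit points, and none of them solves \eqref{limit} with $F=0$.
\end{thm}

\begin{rem}{\rm
With $u_0=0$ and $c_0$ small, the data may be taken as close to rest as we wish, in any $C^j$ norm. Hence no assumption of smallness or smoothness yields a convergence theorem for general ill-prepared data in the torus. Adding unknowns to \eqref{limit} does not help either: no system whose solution is determined by $(q_0,v_0,\vartheta_0)$ can describe all the limit points.}
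\end{rem}

For viscous heat-conducting gases, we can describe the limit points completely.

\begin{thm}\label{th2}
Assume in addition that $\mu>0$ and $\kappa>0$. For $T$ small enough, there is a continuous one-to-one map $\alpha\mapsto(\rho_\alpha,v_\alpha)$ from the unit circle of $\C$ into $C([0,T];C^2)$ such that, with $\alpha(\eps)=\eps^{\,i/\sqrt{27}}$,
\begin{equation}\label{circle}
\lim_{\eps\to0}\ \sup_{[0,T]}\ \Bigl(\|\rho^\eps-\rho_{\alpha(\eps)}\|_{C^2}+\|\PP(\rho^\eps v^\eps)-\PP(\rho_{\alpha(\eps)}v_{\alpha(\eps)})\|_{C^2}\Bigr)=0 .
\end{equation}
Each $(\rho_\alpha,v_\alpha)$ solves \eqref{limit} with
\begin{equation}\label{force}
F=\frac12\sum_\pm\frac{E_\pm}{\lambda_\pm}\,|\nabla\psi_\pm|^2\,\nabla\vartheta .
\end{equation}
Here $\lambda_\pm(t)$ are the two eigenvalues of $A_{\vartheta(t)}$ issued from $\lambda$, which are simple for $t>0$. The $\psi_\pm(t)$ are real normalized eigenfunctions, and $E_\pm(t)$ is the limit energy of the corresponding mode. The initial data and the values $E_\pm(0^+)$ do not depend on $\alpha$.
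\end{thm}

Let us explain the mechanism. The wave $\psi_0$ interferes with any wave $\bar\psi_0$ travelling the other way. Their radiation force then has a standing part, proportional to the interference term $\xi$. By (A2) this force is not a gradient. It displaces the isotherms and creates a temperature grating, whose amplitude $g$ obeys $\ddot g=-M\xi$ for some $M>0$. In turn, the grating reflects the first wave into the second, at the rate $\dot\xi=i|c_0|^2g/\eps$. So $g$ grows with a complex rate proportional to $\eps^{-1/3}e^{-i\pi/6}$.

By (A3), the initial layer leaves a grating of size $\eps$. The instability saturates at size $\eps^{2/3}$. While the amplitude gains the factor $\eps^{-1/3}$, the phase turns by $\tan(\pi/6)\log\eps^{1/3}$. Afterwards the phase is frozen and the grating grows like $t^2$. This gives \eqref{main}.

\medbreak
We close this introduction with some comments.
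\begin{itemize}
\item The force \eqref{force} is of the form predicted in \cite{BDGL,MS2}. The cubic dispersion relation above is familiar from free-electron and collective atomic recoil lasers \cite{BPN,BD}. The monotone quantity $\Sigma$ of Section \ref{s:ode} is borrowed from the study of collisions in celestial mechanics \cite{McGehee}. A log-periodic dependence on a vanishing parameter was observed in shell models of turbulence in \cite{Mailybaev}.
\item Condition (A2) fails if $d=1$ or if $\vartheta_0$ is constant, in agreement with the convergence results quoted above.
\item Our data are not generic, since $\lambda$ is double. Theorem \ref{th1} shows that some non-degeneracy is necessary in any convergence theorem. We make no claim about generic data.
\item We have not proved Theorem \ref{th2} when $\mu\kappa=0$, and we do not treat domains with boundaries.
\end{itemize}

Section \ref{s:tools} contains the spectral and averaging tools. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{s:th1} and \ref{s:th2}, and Proposition \ref{p:adm} in the Appendix.

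\section{Tools}\label{s:tools}

We use the following conventions.
\begin{itemize}
\item The measure on $\T^d$ has total mass $1$. A bar denotes complex conjugation, and the dot product is bilinear. We set $a_0=\vartheta_0$ and $\omega_0=\sqrt{\gamma\lambda}$.
\item The letter $X$ stands for a pair $(a,m)$, with $a$ uniformly close to $a_0$ and $\div m=0$.
\item A map is \emph{regular} if, for some $l$ and all large $r$, it is smooth from $H^{r+l}$ to $H^r$ (or to $\C$), each derivative being bounded on bounded sets. A \emph{polynomial} is a regular map $f(X,\cdot)$ that is polynomial in the real and imaginary parts of its second argument.
\item The symbol $O(\cdot)$ is uniform in $\eps$ and $t$. For functions of $x$ it refers to a Sobolev norm, whose index may decrease from line to line. Only finitely many regular maps occur, and they are composed and differentiated finitely many times. We fix the index $s$ below so large that all these losses are affordable.
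\end{itemize}

\subsection{Uniform bounds}

We rely on Theorem 1.2 of \cite{Alazard}, which covers all $\mu,\kappa\in[0,1]$. For the data \eqref{data} it gives the following.

\begin{prop}\label{p:alazard}
Let $s>1+d/2$ be an integer. There exist $T_0,\eps_0,C>0$ such that, for $\eps\leq\eps_0$, Problem \eqref{NS}--\eqref{data} has a unique classical solution on $[0,T_0]$, and
$$\sup_{[0,T_0]}\|(q,v,\vartheta)\|_{H^s}\leq C,\qquad\hbox{where } q=(p-1)/\eps .$$
\end{prop}

\subsection{The acoustic operator near a double eigenvalue}

By elliptic regularity, the resolvents of $A_a$ are regular in $a$, and $\|A_a^jf\|_{L^2}\approx\|f\|_{H^{2j}}$. The formula $A_a^{-1/2}=\frac2\pi\int_0^\infty(A_a+y^2)^{-1}dy$ shows that $A_a^{-1/2}$ and $\Omega_a:=\sqrt{\gamma A_a}$ are regular too. So is the spectral projector $\Pi_a$ associated with the two eigenvalues close to $\lambda$. Put
$$\psi=\psi(a):=\Pi_a\bigl(\Pi_{a_0}\Pi_a\Pi_{a_0}\bigr)^{-1/2}\psi_0,$$
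the inverse being taken on the range of $\Pi_{a_0}$. The operator applied to $\psi_0$ is a real isometry. Hence $(\psi,\bar\psi)$ is an orthonormal basis of the range of $\Pi_a$; in particular $\int\psi^2=0$. In this basis, $\Omega_a$ has the matrix
$$H(a)=\begin{pmatrix}\omega(a)&\bar g(a)\\ g(a)&\omega(a)\end{pmatrix},\qquad H(a_0)=\omega_0\,{\rm Id}.$$
Squaring it gives $2\omega g=\gamma\int a\nabla\psi\cdot\nabla\psi$. Differentiating at $a_0$ and using $\int\psi^2=0$, we get
\begin{equation}\label{Dg}
Dg(a_0)\,a'=\frac\gamma{2\omega_0}\int a'\,b .
\end{equation}
A function $\Psi$ with mean zero splits as
\begin{equation}\label{split}
\Psi=c_1\psi+c_2\bar\psi+\Psi^\perp,\qquad \Pi_a\Psi^\perp=0 .
\end{equation}
We write $f(X,c)$ for $f(X,c_1\psi+c_2\bar\psi)$, and
$$N=|c_1|^2+|c_2|^2,\qquad n=|c_1|^2-|c_2|^2,\qquad \xi=c_2\bar c_1 .$$

\subsection{Averaging and symmetry}

For a polynomial $f(X,c)$ of degree at most $3$, let $\langle f\rangle$ be the mean of $f(X,e^{i\varphi}c)$ over $\varphi$. It is an affine function of $(N,n,\xi,\bar\xi)$, with coefficients regular in $X$.

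\begin{lem}\label{l:av}
Let $X(t)$ and $c(t)$ be bounded, with $\d_tX=O(1)$ and $\dot c=i\eps^{-1}H(a)c+O(1)$.
\begin{itemize}
\item[(i)] If $f(X,c)$ has degree at most $3$, there is a polynomial $f^\sharp$ such that
$$f=\langle f\rangle+\eps\,\d_tf^\sharp+O(\eps).$$
\item[(ii)] If $f(X,c)$ has degree at most $2$ and takes its values in $\ker\Pi_a$, there is a polynomial $\Theta$ such that
$$\eps\,\d_t\Theta=i\Omega_a\Theta+f+O(\eps).$$
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal D_af=\frac d{d\varphi}f(X,e^{i\varphi H(a)}c)|_{\varphi=0}$. Then $\eps\d_tf=\mathcal D_af+O(\eps)$ for every polynomial $f$. The operator $\mathcal D_a$ preserves the degree, as well as the property $f(e^{i\varphi}c)=e^{ij\varphi}f(c)$. On polynomials with that property it acts by a finite matrix, which equals $ij\omega_0\,{\rm Id}$ when $a=a_0$. For (i), take $f^\sharp=\mathcal D_a^{-1}(f-\langle f\rangle)$.

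In (ii) we have $|j|\leq2$. By (A1), the spectrum of $\Omega_a$ on $\ker\Pi_a$ stays away from these values $j\omega_0$. So we may take $\Theta=(\mathcal D_a-i\Omega_a)^{-1}f$. This inverse is regular, being a sum of Cauchy integrals of $(y-i\Omega_a)^{-1}(y-\mathcal D_a)^{-1}$ around the points $ij\omega_0$.
\end{proof}

Since $a_0$ is symmetric, $\psi(\cT a)=\bar\varpi\,\cT\psi(a)$. Hence $g(\cT a)=\varpi g(a)$, and $g$ vanishes on symmetric functions. Translating both $a$ and $\Psi$ changes $c$ into $\cT c:=(\varpi c_1,\bar\varpi c_2)$. This leaves $N$ and $n$ unchanged, and multiplies $\xi$ by $\varpi$ and $\bar\xi$ by $\bar\varpi$. Identifying coefficients in $\langle f\rangle$ gives the next lemma.

\begin{lem}\label{l:sym}
Let $f$ have degree at most $3$.
\begin{itemize}
\item[(i)] If $f$ is scalar and $f(\cT X,\cT c)=\varpi f(X,c)$, then for symmetric $X$ only the coefficient of $\xi$ in $\langle f\rangle$ can be nonzero.
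\item[(ii)] If $f(\cT X,\cT c)=\cT f(X,c)$, then for symmetric $X$ the coefficients of $1$, $N$ and $n$ in $\langle f\rangle$ are symmetric.
\end{itemize}
\end{lem}

\section{The proof of Theorem \ref{th1}}\label{s:th1}

We first reduce \eqref{NS} to four scalar equations with controlled errors, and then study these equations. The superscript $\eps$ is omitted.

\subsection{Reduction to an ordinary differential system}

\subsubsection*{Step 1. Slow and fast variables}

As in \cite{Alazard,DL}, we subtract $\nabla\phi(\vartheta)$ from the velocity. Set
$$a=1/\rho,\qquad m=\PP(\rho v),\qquad X=(a,m),\qquad \Phi=A_a^{-1}\bigl(\Delta\phi(\vartheta)-\div v\bigr).$$
System \eqref{NS} yields
\begin{align}
\d_ta&=a\div v-v\cdot\nabla a,\qquad \d_tm=-\PP\div(\rho v\otimes v-\mu\sigma),\label{slow}\\
\d_t\vartheta&=-v\cdot\nabla\vartheta-(\gamma-1)\vartheta\div v+\gamma a\Delta\phi(\vartheta)+O(\eps^2),\label{temp}\\
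\d_tq&=\gamma\eps^{-1}A_a\Phi+\mathcal F+O(\eps),\label{q}\\
A_a\d_t\Phi&=-\eps^{-1}A_aq-\div(\mathcal G-\d_ta\,\nabla\Phi),\label{Phi}
\end{align}
where
$$\mathcal F=-v\cdot\nabla q-\gamma q\div v,\qquad \mathcal G=\mu a\div\sigma-v\cdot\nabla v-\nabla\bigl(\phi'(\vartheta)\d_t\vartheta\bigr).$$
In particular $\d_tX=O(1)$, so that
\begin{equation}\label{X0}
X=X_0+O(\eps+t),\qquad X_0:=\bigl(a_0,\PP(u_0/a_0)\bigr).
\end{equation}
Note that $X_0$ is symmetric. We decrease $T_0$ and $\eps_0$ so that $a$ stays close to $a_0$. The total energy $\int\bigl(\frac p{\gamma-1}+\frac{\eps^2}2\rho|v|^2\bigr)$ is conserved and $\int q_0=0$, hence $\int q=O(\eps)$.

Let $V(X)$ be the vector field such that $\PP(V/a)=m$ and $\div V=\Delta\phi(a)$, namely
\begin{equation}\label{V}
V=a(m+\nabla\chi),\qquad \chi=A_a^{-1}\bigl(m\cdot\nabla a-\Delta\phi(a)\bigr).
\end{equation}
Since $\vartheta=a+O(\eps)$, we have $v=V(X)+a\nabla\Phi+O(\eps)$. Introduce the complex acoustic field
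$$\Psi=\gamma^{-1/2}\Bigl(q-\int q\Bigr)-iA_a^{1/2}\Phi .$$
Substituting in \eqref{slow}--\eqref{Phi}, we obtain
\begin{equation}\label{abs}
\d_tX=\mathcal W(X,\Psi)+O(\eps),\qquad \d_t\Psi=i\eps^{-1}\Omega_a\Psi+\mathcal N(X,\Psi)+O(\eps),
\end{equation}
and $\Psi(0)=c_0\psi_0+O(\eps)$. The maps $\mathcal W$ and $\mathcal N$ are polynomials of degree $2$ that commute with $\cT$. We shall need the form of $\mathcal W=(\mathcal W_1,\mathcal W_2)$:
\begin{equation}\label{W}
\mathcal W_1=\mathcal X(X)+a^2\Delta\Phi,\qquad \mathcal W_2=\mathcal Y(X)+(\hbox{linear in }\Phi)-\PP\div(a\nabla\Phi\otimes\nabla\Phi).
\end{equation}
Here $\mathcal X$ and $\mathcal Y$ are the right-hand sides of \eqref{slow} with $(v,\vartheta)$ replaced by $(V(X),a)$. Thus \eqref{limit} reads
$$\d_tX=\bigl(\mathcal X(X),\,\mathcal Y(X)+\PP F\bigr).$$
Observe also that
\begin{equation}\label{rad}
-\PP\div(a\nabla\Phi\otimes\nabla\Phi)=\tfrac12\PP\bigl(|\nabla\Phi|^2\nabla a\bigr)\quad\hbox{if $\Phi$ is an eigenfunction of $A_a$.}
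\end{equation}

\subsubsection*{Step 2. The other acoustic modes}

Split $\Psi$ as in \eqref{split}. By \eqref{abs},
\begin{equation}\label{c}
\dot c=i\eps^{-1}H(a)c+f(X,\Psi)+O(\eps),\qquad \d_t\Psi^\perp=i\eps^{-1}\Omega_a\Psi^\perp+\mathcal N^\perp(X,\Psi)+O(\eps).
\end{equation}
The polynomials $f$ and $\mathcal N^\perp=(1-\Pi_a)\mathcal N-(D\Pi_a\,\mathcal W_1)\Psi$ have degree $2$. In particular Lemma \ref{l:av} applies.

The operator $\Omega_a$ is self-adjoint and commutes with $A_a$. Therefore, if $\d_tY=i\eps^{-1}\Omega_aY+Y_1$, an energy estimate for $A_a^jY$ gives
$$\|Y(t)\|_{H^{2j}}\leq C\|Y(0)\|_{H^{2j}}+C\int_0^t\|Y_1\|_{H^{2j}}.$$
A first application yields $\Psi^\perp=O(\eps+t)$. Next, $\mathcal N^\perp(X,c)$ lies in $\ker\Pi_a$, because $\Pi_a(D\Pi_a)\Pi_a=0$. Let $\Theta$ be given by Lemma \ref{l:av}(ii) for this polynomial. Then $Y=\Psi^\perp-\eps\Theta$ solves the above equation with $Y_1=O(\eps+t)$. Hence
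\begin{equation}\label{tail}
\Psi^\perp=O(\eps+t^2).
\end{equation}

\subsubsection*{Step 3. The four equations}

We remove the oscillations of $a$ by setting
$$a^\flat=a-\eps\gamma^{-1}a^2\Delta A_a^{-1}\Bigl(q-\int q\Bigr),\qquad \tilde g=g(a^\flat).$$
By \eqref{q} and \eqref{W},
\begin{equation}\label{flat}
\d_ta^\flat=\mathcal X(X)+O(\eps),\qquad \tfrac d{dt}\tilde g=h(X)+O(\eps),\qquad h(X):=Dg(a)\,\mathcal X(X).
\end{equation}
At the initial time,
$$a^\flat(0)=a_0-\eps\bigl(\varsigma a_0q_0+(\gamma\lambda)^{-1}a_0^2\Delta q_0\bigr)+O(\eps^2).$$
We insert this in \eqref{Dg}. The part of $q_0$ along $\bar\psi_0$ does not contribute, by symmetry. So, by (A3),
\begin{equation}\label{seed}
\tilde g(0)=\eps g_1+O(\eps^2),\qquad g_1=-\frac{\gamma^{3/2}}{4\omega_0}\,c_0\,\mathsf k\neq0 .
\end{equation}

The difference $\eps^{-1}(g(a)-\tilde g)$ is linear in $\Psi$, up to $O(\eps)$. Therefore \eqref{c} gives
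$$\dot\xi=\frac i\eps\,\tilde g\,n+\mathcal S(X,\Psi)+O(\eps),\qquad \dot n=-\frac4\eps\Im(\bar{\tilde g}\,\xi)+O(1),\qquad \dot N=\mathcal M(X,\Psi)+O(\eps),$$
with polynomials $\mathcal S$ and $\mathcal M$ of degree $3$. Moreover,
$$\tfrac d{dt}h(X)=\mathcal Q(X,\Psi)+O(\eps),\qquad \mathcal Q:=Dh(X)\,\mathcal W .$$
We now apply Lemma \ref{l:av}(i) to these polynomials, evaluated at $(X,c)$. We obtain functions $\tilde X,\tilde h,\tilde\xi,\tilde N$ that differ from $X,h(X),\xi,N$ by $O(\eps)$ and satisfy, up to errors $O(\eps+\|\Psi^\perp\|)$,
\begin{equation}\label{av}
\d_t\tilde X=\langle\mathcal W\rangle,\qquad \tfrac d{dt}\tilde h=\langle\mathcal Q\rangle,\qquad \tfrac d{dt}\tilde\xi=\frac i\eps\,\tilde g\,n+\langle\mathcal S\rangle,\qquad \tfrac d{dt}\tilde N=\langle\mathcal M\rangle .
\end{equation}

Like $g$ and $\xi$, the maps $h$, $\mathcal Q$ and $\mathcal S$ are multiplied by $\varpi$ under translation. In particular $h(X_0)=0$, and Lemma \ref{l:sym}(i) applies to $\mathcal Q$ and $\mathcal S$. We claim that
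\begin{equation}\label{M}
\langle\mathcal Q\rangle(X_0,c)=-M\xi\qquad\hbox{with }M>0 .
\end{equation}
Indeed, for $a=a_0$ and $\Psi^\perp=0$, the function $\Phi=-\lambda^{-1/2}\Im\Psi$ is an eigenfunction, and
$$\langle|\nabla\Phi|^2\rangle=\frac1{2\lambda}\bigl(N|\nabla\psi_0|^2+\bar\xi\,b+\xi\,\bar b\bigr).$$
By \eqref{W} and \eqref{rad}, the coefficient of $\xi$ in $\langle\mathcal W\rangle(X_0,c)$ is $\bigl(0,\frac1{4\lambda}\PP(\bar b\nabla a_0)\bigr)$. Let $U$ be the divergence-free field such that $U/a_0-b\nabla a_0$ is a gradient. It is nonzero by (A2). Varying $m$ in the direction $\PP(\bar b\nabla a_0)$ changes $V$ by $\bar U$, and $\mathcal X$ by $-\bar U\cdot\nabla a_0$. So \eqref{Dg} gives
$$M=\frac\gamma{8\omega_0\lambda}\int b\,\nabla a_0\cdot\bar U=\frac\gamma{8\omega_0\lambda}\int\frac{|U|^2}{a_0}>0 .$$

It remains to take into account that $X$ is not exactly symmetric. Let $X^{\rm sym}=\frac13(X+\cT X+\cT^2X)$ and $\xi^*(t)=\sup_{[0,t]}|\tilde\xi|$. By \eqref{X0} and Lemma \ref{l:sym}(ii), the non-symmetric part of $\langle\mathcal W\rangle$ is $O(\eps+t+|\xi|)$. Integrating \eqref{av}, we get
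$$X-X^{\rm sym}=O(\eps+t^2+t\xi^*).$$
We evaluate $\langle\mathcal Q\rangle$ at $X^{\rm sym}$ and $\langle\mathcal S\rangle$ at $X_0$, using Lemma \ref{l:sym}(i). Together with \eqref{tail} and \eqref{M}, this gives
\begin{equation}\label{four}
\begin{aligned}
\tfrac d{dt}\tilde g&=\tilde h+O(\eps),&\qquad \tfrac d{dt}\tilde h&=-M\tilde\xi+O(\eps+t^2+t\xi^*),\\
\tfrac d{dt}\tilde\xi&=i\eps^{-1}\tilde g\,n+O(\eps+t+|\tilde\xi|),& \tfrac d{dt}n&=-4\eps^{-1}\Im(\bar{\tilde g}\,\tilde\xi)+O(1).
\end{aligned}
\end{equation}
At $t=0$ we have \eqref{seed}, and $\tilde h$, $\tilde\xi$, $n-|c_0|^2$ are $O(\eps)$.

\subsection{The study of the reduced system}\label{s:ode}

Define $\delta$ by $\eps=M|c_0|^2\delta^3$, and rescale:
$$t=\delta\tau,\qquad \tilde g=M|c_0|^2\delta^2G,\qquad \tilde h=M|c_0|^2\delta P,\qquad \tilde\xi=|c_0|^2S,\qquad n=|c_0|^2\nu .$$
System \eqref{four} becomes, for $0\leq\tau\leq T_0/\delta$,
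\begin{equation}\label{ode}
G'=P+e_1,\qquad P'=-S+e_2,\qquad S'=iG\nu+e_3,\qquad \nu'=-4\Im(\bar GS)+e_4 .
\end{equation}
The functions $S$ and $\nu$ are bounded, and
\begin{equation}\label{err}
\begin{aligned}
|e_1|&\leq C\delta^2,&\qquad |e_2|&\leq C\delta^2(1+\tau)^2+C\delta\tau\sup\nolimits_{[0,\tau]}|S|,\\
|e_4|&\leq C\delta,& |e_3|&\leq C\delta^2(1+\tau)+C\delta|S| .
\end{aligned}
\end{equation}
The initial value is $(G,P,S,\nu)(0)=(\delta g_1,0,0,1)+O(\delta^2)$.

\begin{prop}\label{p:ode}
There exist $Z\in\C\setminus\{0\}$, $T\in(0,T_0]$ and $C>0$ such that
$$\limsup_{\delta\to0}\bigl|\delta^2G(t/\delta)-Z\,t^2\,\delta^{\,i/\sqrt3}\bigr|\leq Ct^3\qquad\hbox{for all }t\in[0,T].$$
\end{prop}

\subsubsection*{Step 1. The linear growth}

Let $Y=(G,P,S)$. For $\nu=1$ and without errors, $Y$ solves a linear system $Y'=\mathbf AY$, equivalent to $G'''=-iG$. Its eigenvalues are $\Lambda=e^{-i\pi/6}$, $i$ and $-\bar\Lambda$. With $\ell=\Re\Lambda=\sqrt3/2$ and $Y_\Lambda=(1,\Lambda,-\Lambda^2)$, we have for $\tau\geq0$
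$$|e^{\tau\mathbf A}|\leq Ce^{\ell\tau},\qquad e^{\tau\mathbf A}(1,0,0)=\tfrac13e^{\Lambda\tau}Y_\Lambda+O(1).$$
Put $y=\delta e^{\ell\tau}$. Fix $K$ such that $|\delta g_1e^{\tau\mathbf A}(1,0,0)|\leq Ky/2$. As long as $|Y|\leq Ky$, the last equation of \eqref{ode} gives
$$|\nu-1|\leq C\bigl(y^2+\delta(1+\tau)\bigr).$$
The source term in the equation for $Y$ is then bounded by $Cy\bigl(y^2+\delta(1+\tau)^2\bigr)$, in view of \eqref{err}. Duhamel's formula yields
\begin{equation}\label{lin}
|Y-\delta g_1e^{\tau\mathbf A}(1,0,0)|\leq Cy\bigl(y^2+\delta(1+\tau)^3\bigr).
\end{equation}
By continuity, for small $\delta$, these bounds hold until $y$ reaches a small fixed constant.

Let $\tau_\delta=\ell^{-1}\log(1/\delta)$, so that $\delta e^{\Lambda\tau_\delta}=\delta^{\,i/\sqrt3}$. From now on we use the time $\theta=\tau-\tau_\delta$, and we multiply $G$, $P$ and $S$ by $\delta^{-i/\sqrt3}$. This rotation preserves the form of \eqref{ode}. The errors tend to $0$ locally uniformly in $\theta$. By \eqref{lin} and Ascoli's theorem, every sequence $\delta\to0$ has a subsequence along which $(Y,\nu)$ converges to a solution of \eqref{ode} \emph{without errors}, such that
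\begin{equation}\label{unst}
Y=\tfrac13g_1e^{\Lambda\theta}Y_\Lambda+O(e^{3\ell\theta}),\qquad \nu=1+O(e^{2\ell\theta})\qquad\hbox{as }\theta\to-\infty .
\end{equation}
There is only one such solution. Indeed, the difference $W$ of two of them is $O(e^{2\ell\theta})$. On the other hand, Gronwall's lemma gives $|W(\theta)|\leq Ce^{\ell(\theta-\theta')}|W(\theta')|$ for $\theta'\leq\theta\leq0$, and we may let $\theta'\to-\infty$.

This solution is global, since it satisfies $\nu^2+4|S|^2=1$. We call it the \emph{limit orbit}. The whole family converges to it as $\delta\to0$, locally uniformly in $\theta\in\mathbb R$.

\subsubsection*{Step 2. The limit orbit escapes to infinity}

Introduce
$$r=|G|,\qquad I+iJ=\bar GP,\qquad \mathcal H=\tfrac12|P|^2+\Re(\bar GS),\qquad \Sigma=\tfrac12\,I\,r^{-3/2}.$$
From \eqref{ode} we compute
\begin{equation}\label{ids}
\begin{aligned}
\mathcal H'&=\Re(\bar Pe_2+\bar e_1S+\bar Ge_3),\\
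(J-\nu/4)'&=\Im(\bar e_1P+\bar Ge_2)-e_4/4,\\
I'&=\tfrac32|P|^2-\mathcal H+\Re(\bar e_1P+\bar Ge_2).
\end{aligned}
\end{equation}
The last line is the virial identity. Where $r>0$ we also have $|P|^2=(I^2+J^2)/r^2$ and
\begin{equation}\label{polar}
r'=I/r+O(|e_1|),\qquad (\arg G)'=J/r^2+O(|e_1|/r).
\end{equation}
On the limit orbit, \eqref{unst} gives $\mathcal H=0$ and $J=(\nu-1)/4$. Therefore
$$(\sqrt r)'=\Sigma,\qquad \Sigma'=\tfrac34J^2r^{-7/2}\geq0 .$$
Since $g_1\neq0$, both $r$ and $\Sigma$ are positive near $-\infty$. So they remain positive. Moreover $|P|^2=-2\Re(\bar GS)\leq r$, whence $\Sigma\leq1/2$. Thus $\Sigma$ increases to a limit $\Sigma_\infty>0$, and $\sqrt r/\theta\to\Sigma_\infty$ as $\theta\to+\infty$. As $J$ is bounded, $(\arg G)'=O(\theta^{-4})$, and $\arg G$ has a limit $\varphi_\infty$. We set
$$Z=\Sigma_\infty^2e^{i\varphi_\infty}\neq0 .$$

\subsubsection*{Step 3. Times of order one}

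We return to the perturbed solution, for $\theta\geq1$ and $t=\delta(\theta+\tau_\delta)\leq T$. The symbol $o(1)$ refers to $\delta\to0$, uniformly in that range. By \eqref{err},
$$|e_1|\leq C\delta^2,\qquad |e_2|\leq Ct,\qquad |e_3|+|e_4|\leq C\delta,\qquad \delta\theta\leq t .$$
As $S$ is bounded, $|P|\leq C\theta$ and $r\leq C\theta^2$. Integrating \eqref{ids} from $\theta=1$, where $\mathcal H=o(1)$, we find
$$|\mathcal H|\leq Ct\theta^2+o(1),\qquad |J|\leq C(1+t\theta^3).$$
Let $R\geq1$ be large. On any interval $[R,\theta]$ where $\sqrt r\geq\frac12\Sigma_\infty\theta$, we deduce from \eqref{ids} and \eqref{polar} that
$$|\Sigma'|\leq C\Bigl(\frac{J^2}{\theta^7}+\frac{|\mathcal H|+t\theta^2}{\theta^3}+\frac{\delta^2}{\theta^2}\Bigr)\leq C\Bigl(\frac1{\theta^3}+\frac t\theta\Bigr),\qquad |(\arg G)'|\leq C\Bigl(\frac1{\theta^4}+\frac t\theta\Bigr),$$
and that $(\sqrt r)'=\Sigma+O(\delta^2)$. The constants do not depend on $R$. Furthermore,
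$$\int_R^\theta\frac{\delta(\theta'+\tau_\delta)}{\theta'}\,d\theta'\leq\delta\theta+\delta\tau_\delta\log\theta\leq t+o(1).$$
At $\theta=R$, the solution converges to the limit orbit. Hence, on such an interval,
\begin{equation}\label{outer}
|\Sigma-\Sigma_\infty|+\Bigl|\frac{\sqrt r}\theta-\Sigma_\infty\Bigr|+|\arg G-\varphi_\infty|\leq Ct+\epsilon_R+o(1),
\end{equation}
where $\epsilon_R\to0$ as $R\to\infty$. If $T$ is small, $R$ is large and then $\delta$ is small, this improves the assumed lower bound on $\sqrt r$. So \eqref{outer} holds up to $t=T$.

Finally, $\delta\theta=t+o(1)$. We let $\delta\to0$, then $R\to\infty$, and undo the rotation. This proves Proposition \ref{p:ode}. \qed

\subsection{End of the proof}

The function $a_t:=a_0+t\mathcal X(X_0)$ is symmetric, so $g(a_t)=0$ and $\int a_tb=0$. By \eqref{X0} and \eqref{flat}, $a=a_t+O(\eps+t^2)$. Hence Taylor's formula and \eqref{Dg} give
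$$\tilde g=Dg(a_0)(a-a_t)+O(\eps+t^3)=\frac\gamma{2\omega_0}\int\vartheta\,b+O(\eps+t^3).$$
Since $\delta^{\,i/\sqrt3}$ is a constant multiple of $\eps^{\,i/\sqrt{27}}$, Proposition \ref{p:ode} yields \eqref{main}.

The family $X^\eps$ is relatively compact in $C([0,T];H^{s-1})$, and $\Psi^\eps\rightharpoonup0$ by \eqref{abs}. Every $\alpha$ of modulus $1$ equals $\eps^{\,i/\sqrt{27}}$ along a sequence $\eps\to0$. So for every $\alpha$ there is a limit point $X=(\vartheta,m)$ such that
\begin{equation}\label{alpha}
\int\vartheta(t)\,b=z\,\alpha\,t^2+O(t^3).
\end{equation}
Conversely, every limit point satisfies \eqref{alpha} for some $\alpha$. Different values of $\alpha$ give temperatures that differ on every interval $(0,T')$. Thus $\vartheta^\eps$ and $\rho^\eps$ do not converge.

Along such a sequence, $v^\eps\rightharpoonup V(X)=u+\nabla\phi(\vartheta)$, where $u$ is the weak limit of $\PP v^\eps$. Moreover,
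$$\d_t\vartheta+u\cdot\nabla\vartheta=\vartheta\Delta\phi(\vartheta)-\nabla\phi(\vartheta)\cdot\nabla\vartheta,\qquad \vartheta(0)=\vartheta_0 .$$
This equation is parabolic if $\kappa>0$, and is a transport equation if $\kappa=0$. In both cases $u$ determines $\vartheta$. Therefore $\PP v^\eps$ and $v^\eps$ do not converge either.

Lastly, suppose that a limit point solves \eqref{limit} with $F=0$ near $t=0$. Its first two time derivatives at $t=0$ are then computed from $X_0$ by maps that commute with $\cT$, so they are symmetric. It follows that $\int\vartheta(t)b=O(t^3)$, which contradicts \eqref{alpha}. \qed

\section{The proof of Theorem \ref{th2}}\label{s:th2}

We now assume that $\mu,\kappa>0$. We show that the other acoustic modes stay negligible up to time $T$. We then pass to the limit, and prove that $\alpha$ determines the limit.

\subsubsection*{Step 1. The energy of the other modes}

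Write $\Phi=\Phi^\parallel+\Phi^\perp$ and $q-\int q=q^\parallel+q^\perp$ according to $\Pi_a$. Set $w=a\nabla\Phi^\perp$ and
$$e=\frac12\|\Psi^\perp\|_{L^2}^2=\frac1{2\gamma}\int(q^\perp)^2+\frac12\int\rho|w|^2 .$$
By \eqref{c}, $\dot e=\Re\int\mathcal N^\perp(X,\Psi)\overline{\Psi^\perp}+O(\eps)$. The part of this integral that is linear in $\Psi^\perp$ is, by Lemma \ref{l:av}(ii),
$$\Re\int\mathcal N^\perp(X,c)\overline{\Psi^\perp}=\eps\frac d{dt}\Re\int\Theta\,\overline{\Psi^\perp}+O(\eps).$$
To estimate the rest, we compute $\dot e$ from \eqref{q} and \eqref{Phi}. Up to $O(\eps)$, it equals
$$\frac1\gamma\int\bigl(\mathcal F-(\d_t\Pi_a)q^\parallel\bigr)q^\perp+\int(\mathcal G-\d_ta\nabla\Phi)\cdot\nabla\Phi^\perp-\int\bigl((\d_t\Pi_a)\Phi^\parallel\bigr)A_a\Phi^\perp+\frac12\int\d_ta\,|\nabla\Phi^\perp|^2 .$$
In view of \eqref{temp}, the terms that are at least quadratic in $(q^\perp,\Phi^\perp)$ are of three kinds.
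\begin{itemize}
\item The viscous term $-\mu\int\sigma(w):\nabla w$. By G{\aa}rding's inequality, it is at most $Ce-C^{-1}\|w\|_{H^1}^2$.
\item The thermal term
$$-\int\phi'(a)\bigl(w\cdot\nabla a+(\gamma-1)a\div w\bigr)\div(\rho w).$$
Its leading part is nonpositive, so it is at most $C\sqrt e\,\|w\|_{H^1}$.
\item The remaining terms, which are at most $C\sqrt e\,(\sqrt e+\|w\|_{H^1})$. For $\int q^\perp v\cdot\nabla q^\perp$, this follows by an integration by parts. For the terms with $\d_t\Pi_a$, we use that $\Phi^\perp$ enters $\d_ta$ through $a^2\Delta\Phi^\perp$, and that $\|(D\Pi_a\,a')\psi\|_{H^1}\leq C\|a'\|_{L^2}$. The others follow from H\"older's inequality.
\end{itemize}
Their sum is at most $Ce$. As $e(0)=O(\eps^2)$, Gronwall's lemma gives $e=O(\eps)$. By interpolation, $\Psi^\perp\to0$ in the Sobolev norms that we use, uniformly on $[0,T]$. So \eqref{av} holds with errors $o(1)$.

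\subsubsection*{Step 2. The equations satisfied by a limit point}

Take a sequence along which $\eps^{\,i/\sqrt{27}}\to\alpha$, and along which $X^\eps$ and $N^\eps$ converge uniformly to some $X$ and $N$. By \eqref{flat}, $\tilde g$ converges in $C^1$ to $g(t):=g(a(t))$. Proposition \ref{p:ode} gives
\begin{equation}\label{g}
g(t)=g_*\,\alpha\,t^2+O(t^3),\qquad g_*=\gamma z/(2\omega_0)\neq0 .
\end{equation}
All the constants in this section are independent of the sequence. We decrease $T$ so that $g\neq0$ on $(0,T]$, and put $\hat g=g/|g|$.

Multiplying the last two equations of \eqref{four} by $\eps$ shows that $n^\eps$ and $\Im(\bar{\hat g}\xi^\eps)$ tend weakly to $0$ on $(0,T)$. Let $L^\eps=\Re(\bar{\tilde g}\tilde\xi)/|\tilde g|$. The singular term of \eqref{av} drops out of its derivative:
$$\dot L^\eps=\frac{\Re\bigl(\bar{\tilde g}\langle\mathcal S\rangle\bigr)}{|\tilde g|}+\Bigl(\frac d{dt}\arg\tilde g\Bigr)\frac{\Im(\bar{\tilde g}\tilde\xi)}{|\tilde g|}+o(1).$$
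Locally on $(0,T]$, the second term is bounded and tends weakly to $0$. After extraction, $L^\eps\to L$ locally uniformly on $(0,T]$, and $\xi^\eps\rightharpoonup L\hat g$.

Let $f_*(X,N,\xi)$ denote $\langle f\rangle$ at $n=0$. Since averages are affine in $(N,n,\xi,\bar\xi)$, we may pass to the limit in \eqref{av}:
\begin{equation}\label{lim}
\d_tX=\mathcal W_*,\qquad \dot N=\mathcal M_*,\qquad \dot L=\Re(\bar{\hat g}\,\mathcal S_*),\qquad \ddot g=\mathcal Q_* .
\end{equation}
All the right-hand sides are evaluated at $(X,N,L\hat g)$.

The eigenvectors of $H(a)$ are $(1,\pm\hat g)/\sqrt2$. The relations $n=0$ and $\xi=L\hat g$ mean that the weak limit of $c\otimes\bar c$ is diagonal in that basis, with entries $2E_\pm=\frac12(N\pm2L)$. By \eqref{W} and \eqref{rad}, the first equation of \eqref{lim} is therefore System \eqref{limit} with the force \eqref{force}.

By \eqref{lim}, $L$ is Lipschitz on $(0,T]$. By \eqref{M}, $\ddot g=-ML\hat g+O(t)$. Comparing with \eqref{g}, we obtain
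\begin{equation}\label{init}
X(0)=X_0,\qquad N(0)=|c_0|^2,\qquad M\,L(0^+)=-2|g_*| .
\end{equation}
These values do not depend on $\alpha$.

\subsubsection*{Step 3. Uniqueness for a given $\alpha$}

Fix a large integer $r\leq s-3$, and let $\mathbb H^r=H^{r+1}\times H^r$. We have
$$\mathcal X=a\phi'(a)\Delta a+\mathcal X_1,\qquad \mathcal Y=\PP\bigl(\mu\,a\,\zeta(a)\Delta m\bigr)+\mathcal Y_1,$$
where $(\mathcal X_1,\mathcal Y_1)$ is Lipschitz from bounded sets of $\mathbb H^r$ to $\mathbb H^{r-1}$. Indeed, by \eqref{V}, $V$ is Lipschitz from $\mathbb H^r$ to $H^r$. The only other terms of top order in $\mathcal Y$ are $\mu\PP(\zeta\nabla\div V)$ and $\mu\PP(a\zeta\nabla\Delta\chi)$, and the identity $\PP(f_1\nabla f_2)=-\PP(f_2\nabla f_1)$ lowers their order by one.

So the first equation of \eqref{lim} is parabolic. Its source $\PP F$ is a Lipschitz function of $(a,N,L\hat g)\in H^{r+1}\times\mathbb R\times\C$, with values in $H^{r-1}$.

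Consider two limit points with the same $\alpha$, and mark the second one with a prime. Set
$$y^2=\|X-X'\|_{\mathbb H^r}^2+|N-N'|^2+|L-L'|^2 .$$
The $\mathbb H^r$ energy estimate, together with \eqref{lim} and \eqref{init}, gives
$$y(t)^2\leq C\int_0^t|\hat g-\hat g'|^2 .$$
By \eqref{g}, the number $K=\sup_{(0,T]}t^{-3}|g-g'|$ is finite, and
$$|\hat g-\hat g'|\leq\frac{|g-g'|}{\sqrt{|g||g'|}}\leq(1+Ct)\frac{Kt}{|g_*|}.$$
Hence $y\leq CKt^{3/2}$. By \eqref{M} and \eqref{X0}, the Lipschitz constant of $\mathcal Q_*$ with respect to $\xi$ is at most $M+Ct$. Using \eqref{init}, we get
$$|\ddot g-\ddot g'|\leq(2|g_*|+Ct)\,|\hat g-\hat g'|+Cy\leq(2+C\sqrt t)\,Kt .$$
Integrating twice gives $K\leq(\frac13+C\sqrt T)K$. For $T$ small, this forces $K=0$, and then $y=0$.

Thus $X^\eps$ converges to a limit $X_\alpha=(a_\alpha,m_\alpha)$ whenever $\eps\to0$ and $\eps^{\,i/\sqrt{27}}\to\alpha$. We set $\rho_\alpha=1/a_\alpha$ and $v_\alpha=V(X_\alpha)$. The map $\alpha\mapsto X_\alpha$ is one-to-one by \eqref{alpha}, and continuous by a diagonal argument. Finally, \eqref{circle} follows from the compactness of the circle. \qed

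\appendix
\section{Appendix}

We prove Proposition \ref{p:adm}, using analytic perturbation theory (see \cite[Chap.~VII]{Kato}). For symmetric $a$, the operator $A_a$ preserves the three eigenspaces of $\cT$. Complex conjugation exchanges those associated with $\varpi$ and $\bar\varpi$. Hence (A1)--(A3) are stable under small symmetric perturbations, which gives openness.

\subsubsection*{Step 1. An example}

Consider
$$\vartheta_0=1+\beta_1\cos3x_1+\beta_2f,\qquad f=\sum_{j=2}^d2^{-j}(\cos2x_j+\cos4x_j).$$
For $\beta=0$, the eigenvalue $1$ is simple in $\ker(\cT-\varpi)$, with eigenfunction $e^{ix_1}$. It continues analytically into a pair $(\lambda,\psi_0)$ for small $\beta$.

First take $\beta_1=0$ and $\beta_2\neq0$ small. The frequency in $x_1$ is then preserved by $A_{\vartheta_0}$. Thus $\psi_0=e^{ix_1}\chi_0(x_2,\dots,x_d)$, and $\lambda=1+O(\beta_2^2)$ because $f$ has mean zero.

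On the span of the $e^{ik\cdot x}$ with $|k|^2=1$, or with $|k|^2=4$, the first order perturbation matrix has entries $k\cdot k'\,\hat f(k-k')$. An entry is nonzero only if $k'$ is obtained from $k$ by changing the sign of one nonzero coordinate $k_j$, with $j\geq2$. It then equals $2^{-j}$ times a nonzero constant, which is the same on the whole orbit of $k$ under such sign changes. On each orbit the matrix is therefore a nonzero multiple of a sum of commuting involutions, with distinct weights $2^{-j}$. It is invertible unless $k\in\mathbb Ze_1$. So the eigenvalues issued from $k\notin\mathbb Ze_1$ leave $1$ and $4$ at first order in $\beta_2$.

The eigenvalue issued from $k=\pm2e_1$ is the lowest one with frequency $\pm2$ in $x_1$. Testing with $e^{2ix_1}\chi_0$ shows that it is at most
$$4\lambda-3\int\vartheta_0|\nabla\chi_0|^2<4\lambda,$$
since $\chi_0$ is not constant. This proves (A1). Next, $b=-e^{2ix_1}+O(\beta_2)$, so that
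$$\d_1(b\,\d_2\vartheta_0)-\d_2(b\,\d_1\vartheta_0)=-2i\beta_2e^{2ix_1}\d_2f+O(\beta_2^2)\neq0,$$
which gives (A2). Both conditions persist if $|\beta_1|$ is small enough, depending on $\beta_2$.

The number $\mathsf k$ is analytic in $\beta$. It vanishes when $\beta_1=0$, because the integrand then has frequency $3$ in $x_1$. When $\beta_2=0$, we find
$$\psi_0=e^{ix_1}+\beta_1\Bigl(\frac13e^{-2ix_1}-\frac2{15}e^{4ix_1}\Bigr)+O(\beta_1^2),$$
whence
$$\int\vartheta_0\psi_0\,b=\frac{\beta_1}2+O(\beta_1^2),\qquad \int\vartheta_0^2\,\Delta\psi_0\,b=\beta_1+O(\beta_1^2).$$
Therefore $\mathsf k=\beta_1\bigl(\varsigma/2+1/\gamma+O(|\beta|)\bigr)$, and $\vartheta_0$ is admissible for $0<|\beta_1|\ll|\beta_2|\ll1$.

\subsubsection*{Step 2. Density}

Join this example to an arbitrary smooth positive symmetric function by a segment. By Rellich's theorem, applied in each eigenspace of $\cT$, the eigenvalues and eigenfunctions form analytic branches along the segment. Follow the branch issued from $(\lambda,\psi_0)$.

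The logarithmic derivatives of all the eigenvalues are uniformly bounded. So only finitely many other branches can meet $\lambda$ or $4\lambda$. Conditions (A1)--(A3) thus require that finitely many analytic functions do not vanish. They do not vanish at the starting point. Hence all but finitely many points of the segment are admissible, and density follows. \qed

\begin{thebibliography}{99}

\bibitem{Alazard} T. Alazard, Low Mach number limit of the full Navier-Stokes equations, \emph{Arch. Ration. Mech. Anal.} 180 (2006), 1--73; arXiv:math/0501386.

\bibitem{BD} R. Bonifacio and L. De Salvo, Collective atomic recoil laser (CARL), \emph{Nucl. Instrum. Methods Phys. Res. A} 341 (1994), 360--362.

\bibitem{BPN} R. Bonifacio, C. Pellegrini and L. Narducci, Collective instabilities and high-gain regime in a free electron laser, \emph{Opt. Commun.} 50 (1984), 373--378.

\bibitem{BDG} D. Bresch, B. Desjardins and E. Grenier, Oscillatory limits with changing eigenvalues: a formal study, in \emph{New Directions in Mathematical Fluid Mechanics}, Birkh\"auser, 2010.

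\bibitem{BDGL} D. Bresch, B. Desjardins, E. Grenier and C.-K. Lin, Low Mach number limit of viscous polytropic flows: formal asymptotics in the periodic case, \emph{Stud. Appl. Math.} 109 (2002), 125--149.

\bibitem{Danchin} R. Danchin, Zero Mach number limit for compressible flows with periodic boundary conditions, \emph{Amer. J. Math.} 124 (2002), 1153--1219.

\bibitem{DL} R. Danchin and X. Liao, On the well-posedness of the full low-Mach number limit system in general critical Besov spaces, arXiv:1202.0016.

\bibitem{FN} E. Feireisl and A. Novotn\'y, \emph{Singular Limits in Thermodynamics of Viscous Fluids}, Birkh\"auser, 2009.

\bibitem{GJJO} X. Gu, S. Jiang, Q. Ju and Y. Ou, Low Mach number limit of the full Navier-Stokes equations with no-slip boundary conditions and large temperature variations, arXiv:2610.06567.

\bibitem{JJL} S. Jiang, Q. Ju and F. Li, Incompressible limit of the compressible non-isentropic magnetohydrodynamic equations with zero magnetic diffusivity, arXiv:1111.2926.

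\bibitem{JLM} Q. Ju, R. Li and F. Meng, Low Mach number limit around the planar diffusion wave for 3D Navier-Stokes-Fourier equations, arXiv:2609.27281.

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics}, Vol. 1, Oxford University Press, 1996.

\bibitem{LM} P.-L. Lions and N. Masmoudi, Incompressible limit for a viscous compressible fluid, \emph{J. Math. Pures Appl.} 77 (1998), 585--627.

\bibitem{Mailybaev} A. Mailybaev, Spontaneous stochasticity of velocity in turbulence models, \emph{Multiscale Model. Simul.} 14 (2016), 96--112.

\bibitem{McGehee} R. McGehee, Triple collision in the collinear three-body problem, \emph{Invent. Math.} 27 (1974), 191--227.

\bibitem{MS1} G. M\'etivier and S. Schochet, The incompressible limit of the non-isentropic Euler equations, \emph{Arch. Ration. Mech. Anal.} 158 (2001), 61--90.

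\bibitem{MS2} G. M\'etivier and S. Schochet, Averaging theorems for conservative systems and the weakly compressible Euler equations, \emph{J. Differential Equations} 187 (2003), 106--183.

\bibitem{Schochet} S. Schochet, Fast singular limits of hyperbolic PDEs, \emph{J. Differential Equations} 114 (1994), 476--512.

\bibitem{Sun} C. Sun, Uniform regularity in the low Mach number and inviscid limits for the full Navier-Stokes system in domains with boundaries, arXiv:2204.09799.

\end{thebibliography}

\end{document}
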